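\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Av}{\mathsf A}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\spn}[1]{\langle #1\rangle}

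\begin{document}

\title[The Kolmogorov property of max-stable processes]
{The Kolmogorov property and zero entropy of stationary max-stable processes in terms of their spectral functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions for a stationary max-stable process to have the Kolmogorov property, and for it to have zero entropy. The process is Kolmogorov iff the averages of some positive functional of a spectral function tend to $0$ almost surely along every sequence of finite sets $F_n$ with $|F_n|/\log n\to\infty$. It has positive entropy iff some set of positive exponent measure has multiple correlations that decay exponentially in their order. The same criteria hold for sum-stable processes and for Poisson suspensions of $\bbZ^d$-actions. The main step is a dimension-free lower bound for the entropy of a Poisson superposition of spread random sets. Its proof uses the polynomial Freiman--Ruzsa theorem and Kneser's theorem for linear codes.
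\end{abstract}

\keywords{max-stable process, de Haan representation, Poisson suspension, Kolmogorov property, Pinsker factor, spread measure}
\subjclass[2020]{Primary 60G70, 37A35; Secondary 37A40, 60G10, 60G52, 60G55}
\maketitle

\section{Statement of main results}

\subsection{Introduction}
Let $(\eta(x))_{x\in\cX}$ be a stationary, stochastically continuous max-stable process with $1$--Fr\'echet margins on $\cX=\bbZ^d$ or $\bbR^d$. By de Haan's theorem \cite{dH} we may write
\[
\eta(x)=\bigvee_{i\ge1}U_iY_i(x),\qquad x\in\cX .
\]
Here $U_1>U_2>\dots$ form a Poisson process with intensity $u^{-2}\mathrm du$, and the \emph{spectral functions} $Y_i$ are independent copies of a non-negative process $Y$, independent of $(U_i)$. We may assume that $Y\not\equiv0$ a.s. Building on \cite{St,KS}, Dombry and Kabluchko \cite{DK} showed that three properties of $\eta$ correspond to three modes of decay of $Y$. The process is ergodic iff the Ces\`aro means of $Y$ tend to $0$ in probability, and mixing iff $Y$ itself does. If it is locally bounded, it is a mixed moving maximum iff $Y$ tends to $0$ almost surely.

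Between the last two properties lies the Kolmogorov property. Let $\bbZ^d$ act on the paths of $\eta$ by shifts. The events that generate factors of zero entropy form the \emph{Pinsker $\sigma$-algebra}. The process is \emph{Kolmogorov} if this $\sigma$-algebra is trivial, and it has \emph{zero entropy} if this $\sigma$-algebra contains all events. For $d=1$, the first property says that every finite-valued stationary coding of $\eta$ has a trivial remote past. The second says that every such coding is determined by its past.

For Gaussian sequences these properties mean, respectively, that the spectral measure is absolutely continuous or singular. For infinitely divisible processes without Gaussian part, criteria for ergodicity and mixing are well established \cite{Ma,Sa,R07}, but the results on entropy are partial. Such a process, like $\eta$, is a factor of the Poisson suspension of a measure-preserving action, called the base. The suspension is Bernoulli if the base is dissipative \cite{R07}, Kolmogorov if the base is remotely infinite \cite{R09}, and of zero entropy if the base has singular spectrum \cite{R10}. Janvresse, Meyerovitch, Roy and de la Rue \cite{JMRR} identified its entropy with the Krengel entropy of the base for conservative, \emph{quasi-finite} $\bbZ$-actions. Not every action is quasi-finite \cite{AP}, and in general the Krengel entropy can vanish while the suspension has positive entropy \cite{JR}. Roy \cite{R10} proved that the Pinsker $\sigma$-algebra always comes from a factor of the base, but this factor is defined through the suspension.

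The purpose of this paper is to characterize both properties in terms of a single spectral function, in every dimension and with no further assumption. To our knowledge, no necessary and sufficient condition on the base was known in this generality.

\subsection{Entropy properties of max-stable processes}
Let $X$ be the space of non-zero functions $f:\cX\cap\mathbb Q^d\to[0,\infty)$, with the shifts $T^xf=f(x+\cdot)$, $x\in\bbZ^d$. The functions $U_iY_i$ form a Poisson process on $X$ whose intensity is the \emph{exponent measure}
\[
Q=\int_0^\infty\bbP[uY\in\cdot\,]\,u^{-2}\dd u .
\]
This measure is shift-invariant, $\sigma$-finite, infinite and non-atomic. It is equivalent to the law of $\Phi=U_1Y_1$. For a finite non-empty set $F\subset\bbZ^d$ and a function $g$ on $X$, put
\[
\Av_Fg=\frac1{|F|}\sum_{x\in F}g\circ T^x .
\]
We call a sequence $(F_n)$ of such sets \emph{admissible} if $|F_n|/\log n\to\infty$. The shapes and positions of the $F_n$ are arbitrary.

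\begin{definition}\label{def:sparse}
Let $0<\delta\le1$. A measurable set $W\subset X$ is \emph{$\delta$-sparse} if there are $M,c>0$ such that
\[
Q(\Av_F\ind_W\ge\delta)\le M2^{-c|F|}\quad\text{for all finite non-empty }F\subset\bbZ^d .
\]
It is \emph{exponentially wandering} if it is $\delta$-sparse for every $\delta$. It is \emph{spread} if it is $1$-sparse, that is, if $Q(\bigcap_{x\in F}T^{-x}W)\le M2^{-c|F|}$ for all $F$.
\end{definition}

Our first result characterizes the Kolmogorov property.

\begin{theorem}\label{theo:K}
The following conditions are equivalent:
\begin{itemize}
\item[(a)] $\eta$ is Kolmogorov;
\item[(b)] up to a null set, $X$ is a countable union of exponentially wandering sets;
\item[(c)] there is a measurable $g:X\to(0,\infty)$ such that, for every admissible sequence,
\begin{equation}\label{eq:conv}
\lim_{n\to\infty}\frac1{|F_n|}\sum_{x\in F_n}g\big(\Phi(x+\cdot)\big)=0\quad\text{almost surely};
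\end{equation}
\item[(d)] for every admissible sequence there is a measurable $g:X\to(0,\infty)$ satisfying \eqref{eq:conv}.
\end{itemize}
\end{theorem}

Condition (b) plays the role that wandering and weakly wandering sets play in the Hopf and Neveu decompositions. Condition (c) should be compared with the Blum--Hanson theorem \cite{BH} and its version in infinite measure \cite{KrS}, where mixing corresponds to convergence of such averages in mean square. Thus the Kolmogorov property is an almost sure, or exponential, Blum--Hanson property.

The next theorem treats the opposite extreme.

\begin{theorem}\label{theo:zero}
The following conditions are equivalent:
\begin{itemize}
\item[(a)] $\eta$ has zero entropy;
\item[(b)] every spread set is $Q$-null;
\item[(c)] there is an admissible sequence such that, for every measurable $g\ge0$,
\[
\limsup_{n\to\infty}\frac1{|F_n|}\sum_{x\in F_n}g\big(\Phi(x+\cdot)\big)\ge g(\Phi)\quad\text{almost surely}.
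\]
\end{itemize}
\end{theorem}

We prove both theorems in greater generality. Let $T$ be any measure-preserving $\bbZ^d$-action on a standard, $\sigma$-finite, infinite, non-atomic space $(X,Q)$. Let $\Phi$ have a law equivalent to $Q$, and read $\Phi(x+\cdot)$ as $T^x\Phi$. Then the theorems hold for the Poisson suspension of $T$ in place of $\eta$. They also hold for a stationary infinitely divisible process on $\bbZ^d$ without Gaussian part whose L\'evy measure is such a $Q$. This includes all non-degenerate $\alpha$-stable processes with $\alpha<2$.

\begin{example}
Let $\cX=\bbZ^d$ and $W=\{f:f(0)>1\}$. Then $Q(\Av_F\ind_W\ge\delta)$ is the expectation of the $\lceil\delta|F|\rceil$-th largest of the values $Y(x)$, $x\in F$. If this is exponentially small in $|F|$ for every $\delta$, then $\eta$ is Kolmogorov, because countably many shifts and multiples of $W$ cover $X$. If merely $\bbE\min_{x\in F}Y(x)\le M2^{-c|F|}$ for all $F$, then $\eta$ has positive entropy. Other sets are needed in general. The moving maximum on $\bbZ$ with shape $(1+x^2)^{-1}$ is Bernoulli, but for it this $W$ is not spread.
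\end{example}

The difficult implications are (d)$\Rightarrow$(a) in Theorem~\ref{theo:K} and (a)$\Rightarrow$(b) in Theorem~\ref{theo:zero}. In a large window, many spectral functions are superposed and their labels are lost. One has to show that this loss cannot destroy their individual randomness. We deduce this from the following finite statement, in which logarithms and entropies are to base $2$, as everywhere below.

Let $V$ be a finite set and $\nu$ a finite measure on the non-empty subsets of $V$. Let $N^t$ be a Poisson process with intensity $t\nu$, and put
\[
\xi^t=\sum_{E\in N^t}\ind_E\in\{0,1,2,\dots\}^V,\qquad m(\nu)=\int|E|\,\nu(\mathrm dE),\qquad e_\nu(u)=2^uH\big(\xi^{2^{-u}}\big).
\]

\begin{theorem}\label{theo:core}
For all $0<a<L$ and $M>0$ there is $B=B(a,L,M)$ with the following property. If
\begin{equation}\label{eq:spread}
\nu\{E:v\in E\}\le1,\qquad \nu\{E:F\subset E\}\le M2^{-L|F|}
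\end{equation}
for all $v\in V$ and all non-empty $F\subset V$, then
\[
e_\nu(u)\ge a\,m(\nu)-B|V|/u\quad\text{for all integers }u\ge1.
\]
\end{theorem}

The point is that $B$ depends neither on $V$ nor on the sizes of the sets $E$. The second condition in \eqref{eq:spread} is a form of Talagrand's spread condition \cite{Ta}, known from the theory of thresholds \cite{FKNP}.

Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:col} proves an inverse theorem for colourings of random partitions, from which Theorem~\ref{theo:core} is derived in Section~\ref{sec:core}. Theorems~\ref{theo:K} and~\ref{theo:zero} are proved in Section~\ref{sec:K}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Poisson suspensions and their Pinsker factor}
Let $(X,Q,T)$ be a general action as above. Its \emph{Poisson suspension} is the Poisson process $N$ with intensity $Q$, on which $\bbZ^d$ acts by moving the points. Denote its Pinsker $\sigma$-algebra by $\Pi$. A \emph{partial factor} is an invariant set $X_0\subset X$ together with an invariant $\sigma$-algebra $\cP$ of measurable subsets of $X_0$ on which $Q$ is $\sigma$-finite.

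\begin{theorem}[Roy {\cite[Proposition 3]{R10}}]\label{theo:Roy}
There is a partial factor $(X_0,\cP)$, with $X_0$ possibly null, such that $\Pi=\sigma(N(D):D\in\cP)$.
\end{theorem}

Write $h(D)$ for the entropy of the factor generated by an event $D$.

\begin{lemma}\label{lem:disj}
In a probability-preserving $\bbZ^d$-action, let $A$ be an event of a Kolmogorov factor, and let $h(D_\ell)\to0$. Then $\bbP[A\cap D_\ell]-\bbP[A]\bbP[D_\ell]\to0$.
\end{lemma}

\begin{proof}
Let $h_s$ denote entropy for the action of $s\bbZ^d$. Then
\[
h_s(A)\le h_s(D_\ell)+H(\ind_A\mid\ind_{D_\ell})\le s^dh(D_\ell)+H(\ind_A\mid\ind_{D_\ell}).
\]
Kolmogorov actions are uniformly mixing \cite{RW}, so that $h_s(A)\to H(\ind_A)$ as $s\to\infty$. Hence the mutual information $I(\ind_A;\ind_{D_\ell})$ tends to $0$, and the claim follows from Pinsker's inequality.
\end{proof}

\begin{lemma}\label{lem:transfer}
The process $\eta$ is Kolmogorov iff $N$ is, and has zero entropy iff $N$ has. The same holds for an infinitely divisible process $\zeta$ with L\'evy measure $Q$ and no Gaussian part.
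\end{lemma}

\begin{proof}
The process is a factor of $N$ (for $\zeta$, see \cite{Ma,R07}), which gives the ``if'' parts. For $w\in L^2(Q)$, let $\mathcal E(w)$ be the exponential vector in the Fock space $L^2(\sigma(N))$. By Theorem~\ref{theo:Roy}, $\bbE[\mathcal E(w)\mid\Pi]=\mathcal E(\bar w)$, where $\bar w$ is the projection of $w$ onto $L^2(X_0,\cP)$; see \cite[Section 2]{R10}. Up to non-zero constant factors, $\ind\{\eta(x)\le y\}$ and $\exp(\mathrm iy\zeta(x))$ are the exponential vectors of
\[
w(f)=-\ind\{f(x)>y\}\qquad\text{and}\qquad w(f)=\exp(\mathrm iyf(x))-1 .
\]
In either case these functions, with $y>0$ rational, generate the $\sigma$-algebra of $X$ and have no common zero. Moreover, $\operatorname{Re}w<0$ wherever $w\ne0$.

If the process is Kolmogorov, it is independent of $\Pi$ by Lemma~\ref{lem:disj}. Then all $\bar w$ vanish, so $X_0$ is null. If the process has zero entropy, then $\bar w=w$ for all these $w$. Then $\cP$ is the full $\sigma$-algebra of $X$.
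\end{proof}

\subsection{Three elementary facts}
Let $P$ be a finite set that is a function of a random variable $Z$, and let $R$ be a random subset of $P$. Comparing the law of $R$ with that of a Bernoulli subset of density $p\le1/2$ gives
\begin{equation}\label{eq:subset}
H(R\mid Z)\le\log(1/p)\,\bbE|R|+2p\,\bbE|P|.
\end{equation}
Next, let $\xi$ be the sum of $s$ i.i.d.\ random vectors $\xi_1,\dots,\xi_s$, and let $\varphi$ be bounded. The centred variables $\bbE[\varphi(\xi)\mid\xi_i]$ are projections onto mutually orthogonal spaces, so
\begin{equation}\label{eq:var}
\Var\bbE[\varphi(\xi)\mid\xi_1]\le s^{-1}\Var\varphi(\xi).
\end{equation}
Finally, we use Mecke's formula in the form
\[
\bbE\sum_{E\in N^t}\varphi(E,\xi^t)=t\int\bbE\varphi(E,\xi^t+\ind_E)\,\nu(\mathrm dE).
\]

\section{Colourings of random partitions}\label{sec:col}

\subsection{Definition of the distance to a packing}
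Let $S$ be a finite set. Vectors in $\bbF_2^S$ are multiplied coordinatewise. A \emph{packing} is a family $\rho$ of disjoint non-empty subsets of $S$, and $\spn\rho$ denotes the span of their indicators. The spaces $\spn\rho$ are exactly the subspaces that are closed under multiplication. For a random vector $Z\in\bbF_2^S$ and a subspace $K$, put
\[
\Gamma(Z,K)=\dim K-H(Z)+2H(Z\bmod K),\qquad\Gamma(Z)=\min_\rho\Gamma(Z,\spn\rho).
\]
The first quantity is twice the entropic Ruzsa distance between $Z$ and the uniform law on $K$. Since $H(Z)\le\dim K+H(Z\bmod K)$, we have
\begin{equation}\label{eq:Gamma}
H(Z\bmod K)\le\Gamma(Z,K),\qquad|\dim K-H(Z)|\le\Gamma(Z,K).
\end{equation}
We write $\Gamma(Z\mid W)$ for the mean of $\Gamma$ over the conditional laws of $Z$ given $W$.

\begin{lemma}\label{lem:split}
If $Z_0\in\bbF_2^{S_0}$ and $Z_1\in\bbF_2^{S_1}$ are independent and $Z=(Z_0,Z_1)$, then $\Gamma(Z_0)+\Gamma(Z_1)\le3\Gamma(Z)$.
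\end{lemma}

\begin{proof}
Let $\rho$ be optimal for $Z$, and let $\rho_i$ consist of its members contained in $S_i$. Then $\spn\rho\cap\bbF_2^{S_i}=\spn{\rho_i}$. Conditioning on $Z_{1-i}$ gives $H(Z_i\bmod\spn{\rho_i})\le H(Z\bmod\spn\rho)$. Thus $\Gamma(Z_0)+\Gamma(Z_1)\le\Gamma(Z)+2H(Z\bmod\spn\rho)$, and \eqref{eq:Gamma} applies.
\end{proof}

We need three results from additive combinatorics and coding theory.

\begin{itemize}
\item[(A)] \emph{The polynomial Freiman--Ruzsa theorem} of Gowers, Green, Manners and Tao \cite[Theorem 1.8]{GGMT}. If $Z'$ is an independent copy of $Z$, there is a subspace $K$ with $\Gamma(Z,K)\le12\,(H(Z+Z')-H(Z))$.
\item[(B)] \emph{Slice rank and analytic rank} \cite{AKZ,CM}, in the form of Lampert \cite{La}. Let $f$ be a trilinear form on finite-dimensional $\bbF_2$-spaces, with $f(y,z,\cdot)\equiv0$ for a proportion $2^{-r}$ of the pairs $(y,z)$. Then $f$ vanishes on a product of three subspaces whose codimensions add up to at most $5r+4\log(r+1)+29$.
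\item[(C)] \emph{Kneser's theorem for codes} of Mirandola and Z\'emor \cite[Theorem 3.3 and Section 2.3]{MZ}, applied on the support of the code. If $A\subset\bbF_2^S$ is a subspace, the span $A^2$ of the products of two of its elements is a direct sum of at least $2\dim A-\dim A^2$ non-zero subspaces with disjoint supports.
\end{itemize}

\subsection{An inverse theorem}
Let $\pi$ be a random partition of $S$. Its \emph{colourings} $c_0,c_1,\dots$ are, given $\pi$, independent and uniform on $\spn\pi$. If $\pi$ is deterministic, they are independent. The next proposition is a converse that is uniform in $S$. For an earlier use of (A) to extract a subspace from an entropy that fails to grow, see \cite{ASSV}.

\begin{proposition}\label{prop:inverse}
Put $\Delta=1+3H(c_0)-H(c_0,c_1,c_2)$. Then $\Gamma(c_1\mid c_0)=O(\Delta)$, with an absolute implied constant.
\end{proposition}

\begin{proof}
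Let $H_0=H(c_0)$. We have $H(c_1\mid c_0)\ge H_0-\Delta$ and $H(c_1,c_2\mid c_0)\ge2H_0-\Delta$.

\vspace*{2mm}\noindent
\textit{Step 1: A subspace.} We use the entropic Balog--Szemer\'edi--Gowers argument \cite{Tao,GGMT}. Let $c_1'$ be a conditionally independent copy of $c_1$ given $c_0$. Each of the pairs $(c_1,c_0+c_1')$ and $(c_1',c_0+c_1)$ has entropy at most $2H_0$ and determines $c_0+c_1+c_1'$. Together they determine $(c_0,c_1,c_1')$, whose entropy is at least $3H_0-2\Delta$. By submodularity,
\[
H(c_1+c_1'\mid c_0)\le H(c_0+c_1+c_1')\le H_0+2\Delta\le H(c_1\mid c_0)+3\Delta .
\]
Apply (A) to each conditional law of $c_1$ given $c_0$. We obtain a subspace $K=K(c_0)$ for which the mean of $\Gamma(\cdot,K)$ over these laws is $O(\Delta)$. By \eqref{eq:Gamma},
\[
\bbE\dim K\le H_0+O(\Delta),\qquad H(c_1\bmod K\mid c_0)=O(\Delta).
\]

\noindent
\textit{Step 2: Approximate closure under products.} Since $\spn\pi$ is closed under multiplication, $(c_0,c_1c_2+c_3)$ has the law of $(c_0,c_1)$. Hence the triple $W$ of the residues of $c_1$, $c_2$, $c_1c_2$ modulo $K$ satisfies $H(W\mid c_0)=O(\Delta)$, and
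\begin{equation}\label{eq:fibre}
H(c_1,c_2\mid c_0,W)\ge2H_0-O(\Delta).
\end{equation}
Let $2^{-r}$ be the proportion of pairs $(y,z)\in K\times K$ with $yz\in K$. Consider the pairs $(y,z)$ with prescribed residues of $y$, $z$ and $yz$. For fixed $y$, the possible $z$ form either the empty set or a coset of $\{z\in K:yz\in K\}$. So the number of pairs does not decrease when the residues of $z$ and $yz$ are set to $0$. In the same way the residue of $y$ can then be set to $0$. There are therefore at most $2^{2\dim K-r}$ such pairs, and \eqref{eq:fibre} gives $\bbE r=O(\Delta)$.

\vspace*{2mm}\noindent
\textit{Step 3: A packing.} Fix $c_0$ and apply (B) to the form $(y,z,\ell)\mapsto\ell(yz)$ on $K\times K\times K^\perp$. Let $s=O(r+1)$ be the sum of the three codimensions, and let $A\subset K$ be the intersection of the first two subspaces. Then $A^2$ is annihilated by the third, so
\[
\dim A\ge\dim K-s,\qquad\dim A^2\le\dim A+s .
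\]
Also $A\subset A^2$, because $yy=y$. By (C), $A^2$ splits into at least $\dim A^2-2s$ non-zero summands with disjoint supports. Those of dimension at least $2$ have total dimension at most $4s$. Let $\rho$ consist of the supports of the others. Then $\spn\rho$ has codimension at most $4s$ in $A^2$, and so at most $5s$ in $K+A^2$. Since $|\rho|\le\dim K+s$, we get $\Gamma(Z,\spn\rho)\le\Gamma(Z,K)+11s$ for every $Z$. Averaging over $c_0$ completes the proof.
\end{proof}

\section{Superpositions of spread sets}\label{sec:core}

\subsection{Points and colourings}
We keep the notation of Theorem~\ref{theo:core}, put $n=|V|$, and call the sets $E\in N^t$ \emph{particles}. Independently for each $v$, put the particles containing $v$ in a uniformly random order. The set of \emph{points} is
\[
P=P(\xi^t)=\{(v,i):v\in V,\ 1\le i\le\xi^t_v\},
\]
and the point $(v,i)$ belongs to the $i$-th particle containing $v$. This defines a random partition $\pi$ of $P$. A point $(v,i)$ is \emph{multiple} if $\xi^t_v\ge2$. By \eqref{eq:spread}, $\bbE|P|\le tn$, and the mean number of multiple points is at most $t^2n$.

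Let $c,c_0,c_1,\dots$ be colourings of $\pi$; each assigns a fair bit to every particle. Any $r$ of them split $N^t$ into $2^r$ \emph{classes}. With their induced orders, the classes are independent copies of $N^{t/2^r}$. Besides the count vectors of the classes, these colourings record only how the orders are interleaved at multiple points. Hence, given $\xi^t$ and the $r$ colourings, the classes are independent, and each has its conditional law given its own count vector. For $t=2^{-u}$ and $e=e_\nu$, it also follows that
\begin{equation}\label{eq:col}
0\le H(c_1,\dots,c_r\mid\xi^t)-t\big(e(u+r)-e(u)\big)\le rt^2n .
\end{equation}

A \emph{reduction} $\nu'$ of $\nu$ is its image under a map $E\mapsto E'\subset E$, with the empty set discarded. Reductions preserve \eqref{eq:spread}.

\subsection{Proof of Theorem~\ref{theo:core}}
We take an extremal counterexample. For it, $e$ is almost linear near $u$, so successive colourings are almost independent. Proposition~\ref{prop:inverse} then produces pieces of particles that can be recognized in the superposition and whose colours are almost independent. Deleting such pieces will contradict extremality.

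\vspace*{2mm}\noindent
\textit{Step 1: An extremal counterexample.} Let $B\ge1$ be large. Suppose that, for some $V$,
\[
\Psi(\nu,u)=a\,m(\nu)-e_\nu(u)-Bn/u
\]
takes a positive value with $\nu$ satisfying \eqref{eq:spread}. Some $v$ has $\nu\{E:v\in E\}\ge m(\nu)/n$. The contribution of the value $1$ to $H(\xi^t_v)$ then shows that $e_\nu(u)\ge um(\nu)/(3n)$. So $\Psi<0$ for $u\ge3an$. As $\Psi$ is continuous in $\nu$ on the compact set given by \eqref{eq:spread}, it has a maximizer $(\nu,u)$. Since $m(\nu)\le n$, we have $u>B/a$.

It is therefore enough to reach a contradiction when $u$ is large in terms of $a,L,M$. Below, $O(\cdot)$ and $o(\cdot)$ refer to $u\to\infty$ and depend on $a,L,M$ only. We always apply \eqref{eq:subset} with $p=u^{-10}$.

Replace $(V,\nu)$ by a disjoint union of so many copies that $n\ge2^uu^3$. The function $\Psi$ is additive over disjoint unions, and a reduction of the union is a union of reductions. So we still have
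\begin{equation}\label{eq:max}
\Psi(\nu',u')\le\Psi(\nu,u)\quad\text{for all reductions $\nu'$ of $\nu$ and all }u'\ge1.
\end{equation}
Put
\[
t=2^{-u},\qquad k=\frac{Bn}{u(u-1)} .
\]
Then $n\le u^2k$ and $tk/u\ge1$. At any intensity $\sigma\le2t$, the mean number of multiple points is at most $\sigma^2n=O(\sigma ku^{-10})$.

Write $m,e$ for the quantities attached to $\nu$, and $m',e'$ for those of a reduction. By \eqref{eq:max}, $e(u)-e(u-1)\le k$ and, for $r\ge1$,
\[
e'(u+r)+a(m-m')\ge e(u)+\frac{Bn}u-\frac{Bn}{u+r}\ge e(u)+rk-\frac{2r^2k}u .
\]
On the other hand, \eqref{eq:col} at intensity $2t$ and subadditivity of entropy give
\[
e(u+r)-e(u)\le r\big(e(u)-e(u-1)\big)+2(r+1)tn .
\]
Taking $\nu'=\nu$ and $r=1$ shows that $e(u)-e(u-1)=k+O(k/u)$. Hence
\begin{align}
e(u+r)-e(u)&=rk+O(r^2k/u),&&r\ge-1,\label{eq:linear}\\
e(u+r)-e'(u+r)&\le a(m-m')+O(r^2k/u),&&r\ge1.\label{eq:goal}
\end{align}
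We shall construct a reduction that violates \eqref{eq:goal}.

\vspace*{2mm}\noindent
\textit{Step 2: Packings.} Apply Proposition~\ref{prop:inverse} to the conditional law of $\pi$ given $\xi^{2t}$, and again given $\xi^t$. By \eqref{eq:col} and \eqref{eq:linear}, the mean of $\Delta$ is $O(tk/u)$ in both cases. Given the count vector and $c_0$, the two classes are independent. So Lemma~\ref{lem:split} yields
\[
\Gamma(c\mid\xi^\sigma)=O(tk/u)\qquad\text{for }\sigma=t\text{ and }\sigma=t/2 .
\]
For each value $\xi$ of $\xi^\sigma$, fix an optimal packing $\rho^\sigma(\xi)$ of $P(\xi)$.

Now let $\xi=\xi^t$ and $\rho=\rho^t(\xi)$. By \eqref{eq:Gamma}, \eqref{eq:col} and \eqref{eq:linear},
\begin{equation}\label{eq:rho}
\bbE|\rho|=tk+O(tk/u),\qquad H(c\bmod\spn\rho\mid\xi)=O(tk/u).
\end{equation}
Let $\xi^{(0)},\xi^{(1)}$ be the count vectors of the classes of $c_0$. View $\tilde\rho=\rho^{t/2}(\xi^{(0)})\cup\rho^{t/2}(\xi^{(1)})$ as a packing of $P(\xi)$. In the same way,
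\[
\bbE|\tilde\rho|=tk+O(tk/u),\qquad H(c_1\bmod\spn{\tilde\rho}\mid\xi,c_0)=O(tk/u).
\]
Put $J=\spn\rho\cap\spn{\tilde\rho}$. The residues of $c_1$ modulo $\spn\rho$ and $\spn{\tilde\rho}$ determine its residue modulo $J$, while $H(c_1\mid\xi,c_0)=tk+O(tk/u)$. Hence $\bbE\dim J\ge tk-O(tk/u)$.

The space $J$ is closed under multiplication, so it is spanned by a packing. Each member of that packing is a union of members of $\rho$, and also of members of $\tilde\rho$. It uses at least three members in all, unless it lies in $\rho\cap\tilde\rho$. Therefore $3\dim J\le|\rho|+|\tilde\rho|+|\rho\cap\tilde\rho|$, and
\begin{equation}\label{eq:close}
\bbE|\rho\,\triangle\,\tilde\rho|=O(tk/u).
\end{equation}

\noindent
\textit{Step 3: Pieces of particles.} For each non-empty $C\subset V$, fix $v(C)\in C$. Let $\varphi_C(\xi)$ be the indicator that $\xi=1$ on $C$ and $C\times\{1\}\in\rho^t(\xi)$. Define $\psi_C$ likewise with $\rho^{t/2}$. By \eqref{eq:close} and the bound on multiple points,
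\[
\sum_C\bbE\big|\varphi_C(\xi)-\psi_C(\xi^{(0)})-\psi_C(\xi^{(1)})\big|=O(tk/u).
\]
The absolute value is at least $\xi^{(0)}_{v(C)}\,|\varphi_C(\xi)-\psi_C(\xi^{(0)})|$. Indeed, the latter expression vanishes unless $\xi^{(0)}_{v(C)}=1$, and in that case $\psi_C(\xi^{(1)})=1$ forces $\varphi_C(\xi)=0$. Mecke's formula now gives
\[
\int\sum_{C:\,v(C)\in E}\bbE\big|\varphi_C(\xi+\ind_E)-\psi_C(\xi^{(0)}+\ind_E)\big|^2\,\nu(\mathrm dE)=O(k/u).
\]
By \eqref{eq:var} with $s=2$, each expectation here is at least $\frac12\Var\varphi_C(\xi+\ind_E)$. Put $q(E,C)=\bbE\varphi_C(\xi+\ind_E)$ if $v(C)\in E$, and $q(E,C)=0$ otherwise. We obtain
\begin{equation}\label{eq:q}
\int\sum_Cq(1-q)\dd\nu=O(k/u),\qquad\int\sum_Cq\dd\nu=k+O(k/u),
\end{equation}
where the second relation follows from Mecke's formula and \eqref{eq:rho}.

For fixed $E$, the sets $C$ with $q(E,C)>1/2$ are disjoint. They are contained in $E$, since a given site outside $E$ is occupied with probability at most $t$. In particular, the $\nu$-integral of the number of those with $|C|>u^3$ is at most $n/u^3\le k/u$. By averaging, we can choose $\vartheta\in[0.6,0.8]$ such that
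\begin{equation}\label{eq:threshold}
\int\#\{C:|q(E,C)-\vartheta|\le u^{-5}\}\,\nu(\mathrm dE)=O(ku^{-5}).
\end{equation}
By \eqref{eq:q}, $\int\#\{C:q(E,C)>\vartheta\}\,\nu(\mathrm dE)=k+O(k/u)$.

Fix $\lambda>1$ and $b$, depending only on $a$ and $L$, with $a\lambda<b<L$. Cover $[1,u^3]$ by $O(\log u)$ intervals $[j,\lambda j)$ with $1\le j\le u^3$. For one of them, the definitions
\[
\cC=\{C\subset V:j\le|C|<\lambda j\},\quad\cA(E)=\{C\in\cC:q(E,C)>\vartheta\},\quad k_1=\int|\cA(E)|\dd\nu
\]
give
\begin{equation}\label{eq:k1}
k=O(k_1\log u),\qquad k_1=O(k).
\end{equation}
From now on, $\nu'$ is the reduction $E'=E\setminus\bigcup\cA(E)$. It satisfies $m-m'\le\lambda jk_1$. At any intensity, $R\subset P$ denotes the set of points that it deletes.

At intensity $t$, the mean number of members of $\rho$ contained in $R$ is at least
\[
\bbE\sum_{E\in N^t}\sum_{C\in\cA(E)}\varphi_C(\xi)=t\int\sum_{C\in\cA(E)}q(E,C)\,\nu(\mathrm dE)\ge tk_1-O(tk/u).
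\]
Given $c\bmod\spn\rho$, the restriction of $c$ to $P\setminus R$ is determined by one bit for each of the other members of $\rho$. So \eqref{eq:rho} gives, for $\sigma=t$,
\begin{equation}\label{eq:rest}
H\big(c|_{P\setminus R}\bigm|\xi^\sigma,R\big)\le\sigma\big(k-k_1+O(k/u)\big).
\end{equation}
The same bound holds for every $\sigma=t/2^r$. Indeed, conditioning on $r$ further colourings does not increase the entropy at intensity $t$, and turns it into $2^r$ times the entropy at intensity $t/2^r$.

\vspace*{2mm}\noindent
\textit{Step 4: The case $j\le u^{1/2}$.} Let $r=\lceil u^{3/4}\rceil$. The reduced count vectors of the $2^r$ classes are determined by $\xi^t$, $R$ and the restrictions of $r$ colourings to $P\setminus R$. By \eqref{eq:subset}, $H(R\mid\xi^t)=O(tjk_1\log u)$. Together with \eqref{eq:rest}, this gives
\[
e'(u+r)\le e(u)+r(k-k_1)+O(rk/u+jk_1\log u).
\]
Comparison with \eqref{eq:linear} and \eqref{eq:goal} yields $rk_1=O(r^2k/u+jk_1\log u)$. By \eqref{eq:k1}, this says that $1=O(u^{-1/4}\log u)$, which is false for large $u$. So we may assume that $j>u^{1/2}$.

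\vspace*{2mm}\noindent
\textit{Step 5: Recognizing the pieces.} Put $r=\lceil15\log u\rceil$ and $\tau=t/2^r$, and let $\sigma\in\{\tau,\tau/2\}$. Let $\alpha=\bigcup_{E\in N^\sigma}\cA(E)\subset\cC$ be the family of deleted pieces. We estimate it from $\xi^\sigma$ by
\[
\beta=\{C\in\cC:\hat\varphi_C(\xi^\sigma)>\vartheta\},\qquad\text{where }\hat\varphi_C(z)=\bbE\varphi_C(z+\xi^{t-\sigma}).
\]
If $C\in\beta$, then some particle contains $v(C)$, for otherwise $\hat\varphi_C(\xi^\sigma)\le t$. So for each $C\in\alpha\,\triangle\,\beta$ there is a particle $E\ni v(C)$ such that exactly one of $q(E,C)$ and $\hat\varphi_C(\xi^\sigma)$ exceeds $\vartheta$. For fixed $E\ni v(C)$, the variable $\hat\varphi_C(\xi^\sigma+\ind_E)$ has mean $q(E,C)$. By \eqref{eq:var}, its variance is at most $u^{-15}q(E,C)$. Mecke's formula, Chebyshev's inequality, \eqref{eq:q} and \eqref{eq:threshold} give
\begin{equation}\label{eq:decode}
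\bbE|\alpha\,\triangle\,\beta|=O(\sigma ku^{-5}).
\end{equation}
The set $R$ differs from $\{(v,i)\in P:v\in\bigcup\beta\}$ only at multiple points and at sites covered by $\alpha\,\triangle\,\beta$. Since $j\le u^3$, the difference has mean size $O(\sigma ku^{-2})$. By \eqref{eq:subset},
\begin{equation}\label{eq:R}
H(R\mid\xi^\sigma)=O(\sigma k/u).
\end{equation}

\noindent
\textit{Step 6: The pieces are unpredictable.} Put $\eps=k(\log u)^2/u$, so that $\eps=o(k_1)$. In the rest of the proof, $P,R,\alpha,\beta$ refer to $N^\tau$. A colouring $c$ splits $N^\tau$ into classes $N^{(0)},N^{(1)}$, whose families of pieces we denote by $\alpha_0,\alpha_1$. Let $\chi$ and $\chi'$ be the count vectors of $N^{(1)}$ before and after the reduction. The variable
\[
Z=\big(\xi^\tau,R,c|_{P\setminus R}\big)
\]
determines $\beta$ and $\chi'$.

By \eqref{eq:col} and \eqref{eq:linear}, $H(c\mid\xi^\tau)\ge\tau k-O(\tau\eps)$. Then \eqref{eq:rest} and \eqref{eq:R} give $H(c\mid Z)\ge\tau k_1-O(\tau\eps)$. A point of $R$ has colour $1$ iff its site is covered by $\alpha_1\cap\beta$, unless it is multiple or its site is covered by $\alpha\setminus\beta$. As in \eqref{eq:R}, it follows that $H(c\mid Z,\alpha_1\cap\beta)=O(\tau\eps)$. Since $\bbE|\beta|\le\tau k_1+O(\tau\eps)$ by \eqref{eq:decode}, we conclude that
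\begin{equation}\label{eq:fair}
H(\alpha_1\cap\beta\mid Z)\ge\bbE|\beta|-O(\tau\eps).
\end{equation}

The few unrecognized pieces could carry much information, and we add noise to limit it. Let $\gamma\subset\cC$ contain each member of $\cC$ with probability $\theta=2^{-bj}$, independently of the other members and of everything else. Put $\omega=\alpha_1\cup\gamma$. Given $(\alpha_1,Z)$, the relative entropy of the law of $\omega\setminus\beta$ with respect to that of $\gamma\setminus\beta$ is $bj\,|\alpha_1\setminus\beta|$. Hence, by \eqref{eq:decode},
\begin{equation}\label{eq:cap}
I(\alpha_1;\omega\setminus\beta\mid Z)\le bj\,\bbE|\alpha_1\setminus\beta|=O(\tau\eps).
\end{equation}
Order $\cC$ linearly, let $\omega_{<C}$ be the part of $\omega$ preceding $C$, and consider the family of predictable sets
\[
\cD=\big\{C\in\cC:\ \bbP[C\in\alpha_1\mid\omega_{<C},\chi']>\theta\big\}.
\]
By Markov's inequality and the second condition in \eqref{eq:spread},
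\[
\bbP[C\in\cD]\le\theta^{-1}\bbP[C\in\alpha_1]\le M2^{-(L-b)j}\le M2^{-(L-b)\sqrt u}.
\]
The family $\cD$ is a function of $(N^{(1)},\gamma)$, so it is independent of $\alpha_0$. Therefore
\begin{equation}\label{eq:false}
\bbE|(\beta\cap\cD)\setminus\alpha_1|\le\bbE|\beta\setminus\alpha|+\bbE|\alpha_0\cap\cD|=O(\tau\eps).
\end{equation}

By \eqref{eq:cap}, the bound \eqref{eq:fair} remains valid if we also condition on $\omega\setminus\beta$. We may further condition on $\gamma\cap\beta$, which is independent of $(\alpha_1,\omega\setminus\beta)$ given $Z$. Now reveal the bits $\ind\{C\in\alpha_1\}$, $C\in\beta$, in order. When $C$ is reached, $\omega_{<C}$ and $\chi'$ are known, and hence we know whether $C\in\cD$. Predict the value $1$ with probability $3/4$ if $C\in\cD$, and with probability $1/2$ otherwise. The entropy is at most the mean logarithmic loss of this prediction, and $\log(4/3)<1/2$. Thus
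\[
\bbE|\beta|-O(\tau\eps)\le\bbE|\beta|-\tfrac12\bbE|\beta\cap\cD\cap\alpha_1|+\bbE|(\beta\cap\cD)\setminus\alpha_1| .
\]
With \eqref{eq:decode} and \eqref{eq:false}, this gives $\bbE|\alpha_1\cap\cD|=O(\tau\eps)$. Each $C$ occurs as a piece in $N^{(1)}$ a Poisson number of times with mean at most $\tau/2$, so $\bbE|\alpha_1|\ge(1-\tau)\tau k_1/2$. Hence
\begin{equation}\label{eq:unpred}
\bbE|\alpha_1\setminus\cD|\ge(1-o(1))\,\tau k_1/2 .
\end{equation}

\noindent
\textit{Step 7: Conclusion.} By the chain rule, $I(\alpha_1;\omega\mid\chi')$ is a sum over $C\in\cC$ of mean relative entropies. The term for $C$ compares the law of $\ind\{C\in\omega\}$ given $(\alpha_1,\omega_{<C},\chi')$ with its law given $(\omega_{<C},\chi')$. If $C\in\alpha_1\setminus\cD$, the first law is concentrated at $1$, to which the second gives mass at most $2\theta$. So
\[
I(\alpha_1;\omega\mid\chi')\ge(bj-1)\,\bbE|\alpha_1\setminus\cD| .
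\]
For an upper bound, let $\beta_1$ be the estimate of $\alpha_1$ from $\chi$ given by Step~5 with $\sigma=\tau/2$. Then
\begin{align*}
I(\alpha_1;\omega\mid\chi')&\le H(\chi\mid\chi')+I(\alpha_1;\omega\setminus\beta_1\mid\chi,\chi')+H(\beta_1\setminus\alpha_1\mid\chi)\\
&\le H(\chi\mid\chi')+O(\tau\eps).
\end{align*}
Here the second term was bounded as in \eqref{eq:cap}, and the third by \eqref{eq:subset} and \eqref{eq:decode}. Also, $H(\chi'\mid\chi)=O(\tau\eps)$ by \eqref{eq:R}. Using \eqref{eq:unpred} and $j>u^{1/2}$, we find
\[
e(u+r+1)-e'(u+r+1)=\frac2\tau\big(H(\chi\mid\chi')-H(\chi'\mid\chi)\big)\ge(b-o(1))\,jk_1 .
\]
By \eqref{eq:goal}, the left-hand side is at most $a\lambda jk_1+O(\eps)$. Since $b>a\lambda$, this is impossible for large $u$. \qed

\subsection{Spread sets carry entropy}
We return to the suspension $N$ of a general action $(X,Q,T)$.

\begin{corollary}\label{cor:positive}
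If $W$ is spread and $Q(W)>0$, then $N(W)$ is not $\Pi$-measurable.
\end{corollary}

\begin{proof}
Taking $F=\{0\}$ shows that $Q(W)<\infty$. For a cube $V\subset\bbZ^d$, let $\nu$ be the image of $Q/Q(W)$ under $z\mapsto\{x\in V:T^xz\in W\}$, with the empty set discarded. Then $m(\nu)=|V|$, and \eqref{eq:spread} holds with constants independent of $V$. Take $a=L/2$, and fix $u\ge2B/a$ with $2^{-u}\le Q(W)$. The vector $(N(T^{-x}W))_{x\in V}$ has the law of $\xi^{Q(W)}$, which is the sum of $\xi^{2^{-u}}$ and an independent vector. By Theorem~\ref{theo:core}, its entropy is at least $2^{-u-1}a|V|$. So $N(W)$, which has finite entropy, generates a factor of positive entropy.
\end{proof}

\section{Kolmogorov/non-Kolmogorov decomposition}\label{sec:K}

\subsection{Towers}
A \emph{tower} with shape $F$ and base $G$ is a set $\bigcup_{x\in F}T^xG$ in which the sets $T^xG$, $x\in F$, are disjoint. The next lemma makes any set sparse by removing towers of small entropy.

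\begin{lemma}\label{lem:towers}
Suppose that $T$ is free. Let $Q(A)<\infty$, $0<\delta\le1$ and $\ell\ge1$. There are a $\delta$-sparse set $A'\subset A$ and countably many towers $R_i$, with shapes $S_i$ and bases $G_i$, such that:
\begin{itemize}
\item[(i)] $A\setminus A'\subset\bigcup_iR_i$ and $\sum_iQ(R_i)\le Q(A\setminus A')/\delta$;
\item[(ii)] $|S_i|\ge\ell$ and $Q(G_i)\ge|S_i|^{-2}2^{-|S_i|/\ell}$;
\item[(iii)] the factor of $N$ generated by all $N(G_i)$ has entropy at most $\kappa_\ell Q(A)/\delta$, where $\kappa_\ell\to0$ depends only on $\ell$.
\end{itemize}
For $\delta=1$, the towers partition $A\setminus A'$ modulo null sets.
\end{lemma}

\begin{proof}
Start with $A'=A$, and go through the finite sets $S$ with $|S|\ge\ell$ in some order. Suppose that $D=\{\Av_S\ind_{A'}\ge\delta\}$ has measure greater than $2^{-|S|/\ell}$. Choose a subset $G\subset D$, maximal modulo null sets, that is the base of a tower with shape $S$. By freeness and maximality, the sets $T^yG$, $y\in S-S$, cover $D$. So $Q(G)\ge|S|^{-2}Q(D)$.

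Remove this tower from $A'$. The measure of $A'$ decreases by at least $\delta$ times the measure of the tower. After finitely many repetitions, $Q(D)\le2^{-|S|/\ell}$, and we pass to the next $S$. Later removals preserve this inequality. For $|S|<\ell$ we have $Q(D)\le Q(A)/\delta$. Hence the limiting set $A'$ is $\delta$-sparse, and (i), (ii) hold. The last assertion follows from (i).

A non-negative integer-valued variable with mean $y$ has entropy at most $y\log(\mathrm e+\mathrm e/y)$. By (ii),
\[
H(N(G_i))\le Q(G_i)\big(|S_i|/\ell+2\log|S_i|+3\big)\le\kappa_\ell Q(R_i),
\]
with $\kappa_\ell=1/\ell+\sup_{s\ge\ell}(2\log s+3)/s$. Summing over $i$ proves (iii).
\end{proof}

\begin{proposition}\label{prop:sweep}
Let $(X_0,\cP)$ be a partial factor in which every spread set is null. Then there is an admissible sequence $(F_n)$ such that
\[
\int_D\limsup_{n\to\infty}\Av_{F_n}g\dd Q\ge\int_Dg\dd Q
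\]
for all bounded measurable $g\ge0$ on $X$ and all $D\in\cP$ of finite measure.
\end{proposition}

\begin{proof}
Realize the partial factor as an action on a standard space. It is the union of its free part and of the sets of fixed points of the maps $T^y$, $y\ne0$. In the free part, choose sets $D_\ell\in\cP$ with $Q(D_\ell)\le\ell$ such that every set of $\cP$ of finite measure in that part is the limit in measure of a subsequence.

Apply Lemma~\ref{lem:towers} within the factor to $D_\ell$, with $\delta=1$ and parameter $\ell$. The remaining set is spread, hence null. Keep finitely many of the towers, so that their union $D_\ell'$ satisfies $Q(D_\ell\setminus D'_\ell)\le1/\ell$. Let $\cF_\ell$ be the finite family of the sets $S_i-x$, $x\in S_i$, for these towers. By (i) and (ii), $\cF_\ell$ has no member of size $s<\ell$, and at most $s^32^{s/\ell}$ members of size $s\ge\ell$.

Let $\cF$ be the union of all $\cF_\ell$, together with the progressions $\{y,2y,\dots,sy\}$ for $0<|y|\le s$. For fixed $\ell_0$, the families with $\ell<\ell_0$ are finite, and the others contain at most $s^52^{s/\ell_0}$ sets of size at most $s$. Hence $\cF$ has $2^{o(s)}$ members of size at most $s$. Listing $\cF$ in order of size gives an admissible sequence $(F_n)$. Put $g^*=\limsup_n\Av_{F_n}g$.

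Let $D$ lie in the free part. Define $g_\ell=\Av_{S_i-x}g$ on each level $T^xG_i$ of $D_\ell'$, and $g_\ell=0$ elsewhere. Then $\int g_\ell\dd Q=\int_{D'_\ell}g\dd Q$ and $\limsup_\ell g_\ell\le g^*$. Along a subsequence with $Q(D'_\ell\,\triangle\,D)\to0$, we have $\int_Dg_\ell\dd Q\to\int_Dg\dd Q$. Fatou's lemma gives the claim.

If instead $T^yD=D$ for some $y\ne0$, then $\int_D\Av_{\{y,\dots,sy\}}g\dd Q=\int_Dg\dd Q$ for all $s$, and Fatou's lemma applies again. A general $D$ is a countable disjoint union of sets of these two kinds.
\end{proof}

\subsection{Characterization using spectral functions}
By Lemma~\ref{lem:transfer}, we may replace the process by its suspension $N$. Almost sure statements about $\Phi$ are statements that hold $Q$-almost everywhere. We also note that if $Q(D)<\infty$ and $T^yD=D$ for some $y\ne0$, then $N(D)$ is invariant under a non-zero shift and is therefore $\Pi$-measurable.

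\begin{proof}[Proof of Theorem~\ref{theo:K}]
\textit{Proof of (a) $\Rightarrow$ (b).} By the last observation, $T$ is free modulo a null set. Fix $A$ of finite measure and $\delta\in(0,1]$. For each $\ell$, let $A'_\ell$ be the set from Lemma~\ref{lem:towers}, and let $D_\ell$ be the union of the towers. By (iii), $h(\{N(D_\ell)=0\})\to0$. The covariance of the events $\{N(A)=0\}$ and $\{N(D_\ell)=0\}$ is
\[
\mathrm e^{-Q(A)-Q(D_\ell)}\big(\mathrm e^{Q(A\cap D_\ell)}-1\big)\ge\mathrm e^{-2Q(A)/\delta}\,Q(A\setminus A'_\ell).
\]
So Lemma~\ref{lem:disj} gives $Q(A\setminus A'_\ell)\to0$. Given $\eps>0$, we can thus find for each $i\ge1$ a $(1/i)$-sparse subset of $A$ whose complement in $A$ has measure at most $\eps2^{-i}$. The intersection of these subsets is exponentially wandering and has measure at least $Q(A)-\eps$. This proves (b).

\vspace*{2mm}\noindent
\textit{Proof of (b) $\Rightarrow$ (c).} Let $W_1,W_2,\dots$ be exponentially wandering sets covering $X$ modulo a null set. If $(F_n)$ is admissible, then $\sum_n2^{-c|F_n|}<\infty$ for all $c>0$. By the Borel--Cantelli lemma, $\Av_{F_n}\ind_{W_i}\to0$ a.e. Take $g=\sum_i2^{-i}\ind_{W_i}$, redefined as $1$ on the null set where it vanishes.

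\vspace*{2mm}\noindent
\textit{Proof of (c) $\Rightarrow$ (d) $\Rightarrow$ (a).} The first implication is trivial. Suppose that (a) fails. Then the partial factor of Theorem~\ref{theo:Roy} contains a set $D$ with $0<Q(D)<\infty$. By Corollary~\ref{cor:positive}, all its spread sets are null. Take the sequence from Proposition~\ref{prop:sweep}. For every $g>0$,
\[
\int_D\limsup_{n\to\infty}\Av_{F_n}g\dd Q\ge\int_D(g\wedge1)\dd Q>0,
\]
so (d) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:zero}]
The implication (a) $\Rightarrow$ (b) is Corollary~\ref{cor:positive}. The implication (b) $\Rightarrow$ (c) follows from Proposition~\ref{prop:sweep}, applied to the full $\sigma$-algebra and to truncations of $g$.

\vspace*{2mm}\noindent
\textit{Proof of (c) $\Rightarrow$ (b).} Let $W$ be spread. A union bound over the subsets of $F$ of size $\lceil\delta|F|\rceil$ shows that $W$ is $\delta$-sparse for some $\delta<1$ close to $1$. By the Borel--Cantelli lemma, $\limsup_n\Av_{F_n}\ind_W\le\delta$ a.e. Then (c) with $g=\ind_W$ gives $Q(W)=0$.

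\vspace*{2mm}\noindent
\textit{Proof of (b) $\Rightarrow$ (a).} Let $A$ have finite measure and lie in the free part of $X$. In Lemma~\ref{lem:towers} with $\delta=1$, the set $A'$ is null. So $N(A)$ belongs to factors of arbitrarily small entropy, and is $\Pi$-measurable. The same holds if $A$ consists of fixed points of some $T^y$, $y\ne0$. These variables generate $\sigma(N)$.
\end{proof}

\subsection{The decomposition and an open question}
Theorem~\ref{theo:K} adds a decomposition to those of \cite{DK}. Measurable subsets of exponentially wandering sets are exponentially wandering, so these sets have a measurable union $X_K$ in the sense of \cite{Aa}. The family is stable under shifts and under multiplication of paths by positive constants. Hence $X_K$ is invariant under both operations, modulo null sets. It follows that
\[
\eta_K=\bigvee_{i\ge1}U_iY_i\ind\{U_iY_i\in X_K\}\qquad\text{and}\qquad\eta_*=\bigvee_{i\ge1}U_iY_i\ind\{U_iY_i\notin X_K\}
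\]
are independent stationary max-stable processes, either of which may vanish, and that $\eta=\eta_K\vee\eta_*$. Their laws depend only on the law of $\eta$. By Theorem~\ref{theo:K}, $\eta_K$ is Kolmogorov, and $\eta$ is Kolmogorov iff $\eta_*=0$.

Unlike the cones that describe the dissipative and null parts in \cite{DK}, the set $X_K$ and the function $g$ in Theorem~\ref{theo:K} depend on the law of $\eta$. Our arguments also do not decide when a Kolmogorov max-stable process is Bernoulli. Can the Bernoulli property be characterized in terms of a single spectral function as well?

\begin{thebibliography}{99}

\bibitem{Aa} J. Aaronson, \emph{An Introduction to Infinite Ergodic Theory}, Amer. Math. Soc., 1997.

\bibitem{AP} J. Aaronson and K. K. Park, Predictability, entropy and information of infinite transformations, \emph{Fund. Math.} 206 (2009).

\bibitem{ASSV} E. Abbe, C. Sandon, V. Shashkov and M. Viazovska, Polynomial Freiman--Ruzsa, Reed--Muller codes and Shannon capacity, arXiv:2411.13493.

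\bibitem{AKZ} K. Adiprasito, D. Kazhdan and T. Ziegler, On the Schmidt and analytic ranks for trilinear forms, arXiv:2102.03659.

\bibitem{BH} J. R. Blum and D. L. Hanson, On the mean ergodic theorem for subsequences, \emph{Bull. Amer. Math. Soc.} 66 (1960).

\bibitem{CM} A. Cohen and G. Moshkovitz, Structure vs.\ randomness for bilinear maps, \emph{Discrete Anal.} (2022), Paper No. 12.

\bibitem{dH} L. de Haan, A spectral representation for max-stable processes, \emph{Ann. Probab.} 12 (1984).

\bibitem{DK} C. Dombry and Z. Kabluchko, Ergodic decompositions of stationary max-stable processes in terms of their spectral functions, \emph{Stochastic Process. Appl.} 127 (2017).

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, \emph{Ann. of Math.} 201 (2025).

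\bibitem{JMRR} \'E. Janvresse, T. Meyerovitch, E. Roy and T. de la Rue, Poisson suspensions and entropy for infinite transformations, \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem{JR} \'E. Janvresse and T. de la Rue, Zero Krengel entropy does not kill Poisson entropy, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48 (2012).

\bibitem{KS} Z. Kabluchko and M. Schlather, Ergodic properties of max-infinitely divisible processes, \emph{Stochastic Process. Appl.} 120 (2010).

\bibitem{KrS} U. Krengel and L. Sucheston, On mixing in infinite measure spaces, \emph{Z. Wahrsch. Verw. Gebiete} 13 (1969).

\bibitem{La} A. Lampert, Slice rank and analytic rank for trilinear forms, \emph{Discrete Anal.} (2025), Paper No. 25; arXiv:2404.19704.

\bibitem{Ma} G. Maruyama, Infinitely divisible processes, \emph{Theory Probab. Appl.} 15 (1970).

\bibitem{MZ} D. Mirandola and G. Z\'emor, Critical pairs for the product Singleton bound, \emph{IEEE Trans. Inform. Theory} 61 (2015); arXiv:1501.06419.

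\bibitem{R07} E. Roy, Ergodic properties of Poissonian ID processes, \emph{Ann. Probab.} 35 (2007).

\bibitem{R09} E. Roy, Poisson suspensions and infinite ergodic theory, \emph{Ergodic Theory Dynam. Systems} 29 (2009).

\bibitem{R10} E. Roy, Poisson--Pinsker factor and infinite measure preserving group actions, \emph{Proc. Amer. Math. Soc.} 138 (2010); numbering as in arXiv:0909.1425.

\bibitem{RW} D. J. Rudolph and B. Weiss, Entropy and mixing for amenable group actions, \emph{Ann. of Math.} 151 (2000).

\bibitem{Sa} G. Samorodnitsky, Null flows, positive flows and the structure of stationary symmetric stable processes, \emph{Ann. Probab.} 33 (2005).

\bibitem{St} S. Stoev, On the ergodicity and mixing of max-stable processes, \emph{Stochastic Process. Appl.} 118 (2008).

\bibitem{Ta} M. Talagrand, Are many small sets explicitly small?, \emph{Proc. 42nd ACM Symposium on Theory of Computing} (2010).

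\bibitem{Tao} T. Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} 19 (2010).

\end{thebibliography}

\end{document}
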